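\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{thmtools,thm-restate}
\usepackage{framed,booktabs}
\usepackage[noline,noend,linesnumbered,ruled]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\DT}{\textnormal{\textsc{DT}}}
\newcommand{\OMC}{\textnormal{\textsc{OMC}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\SetEndCharOfAlgoLine{}

\title{Minimum Cut of Non-Sparse Graphs in Deterministic Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finding the cheapest way to disconnect a network is one of the oldest tasks in combinatorial optimisation. In the minimum cut problem we are given an undirected graph with $n$ vertices and $m$ weighted edges, and must divide the vertices into two groups joined by edges of the least total weight. For graphs with $m\geq n^{1+\eps}$, the fastest known algorithm that succeeds with high probability takes $\cO(m\log n)$ time, and the fastest deterministic one takes $m\log^{\cO(1)}n$ time. Both examine many spanning trees, and read the whole graph for each of them.

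We show that a constant number of passes over the edges is enough. We build a one-sided decomposition of a bipartite graph, similar to the one that Bernardini, Bonizzoni and Gawrychowski used for a problem on phylogenies, and apply it both to replace random sampling and to evaluate the cuts arising from all the trees. The result is a deterministic algorithm that finds an exact minimum cut in $\cO(m+n^{1+\eps})$ time for any fixed $\eps>0$. This is optimal whenever $m\geq n^{1+\eps}$.
\end{abstract}

\section{Introduction}

A cut of an undirected graph divides its vertices into two nonempty groups, and its weight is the total weight of the edges that join them. The smallest weight of a cut measures how well the graph is connected. Computing it is a basic step in the analysis of network reliability, in clustering, and in cutting-plane methods.

Karger~\cite{karger} showed that a minimum cut can be found in near-linear time with randomisation. Later work has pursued two separate goals: removing the logarithmic factors from his bound, and removing the random choices from his algorithm.

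We consider both goals together, and ask whether a minimum cut of a weighted graph can be found deterministically in linear time. To the best of our knowledge this has been open even for complete graphs, and even for algorithms that are only correct with high probability. We answer the question for all \emph{non-sparse} graphs, by which we mean graphs with $n$ vertices and $m\geq n^{1+\eps}$ edges for a fixed $\eps>0$.

\paragraph{Related work.}
The main bounds known to us are listed below. The randomised algorithms are correct with high probability, and the entries marked ``simple'' apply only to unweighted graphs without parallel edges.

\begin{center}
\small
\begin{tabular}{lll}
\toprule
\textbf{Randomised} & \textbf{Time} & \textbf{Graphs}\\
\midrule
Karger~\cite{karger} & $\cO(m\log^3 n)$ and $\cO(n^2\log n)$ & weighted\\
Gawrychowski et al.~\cite{gmw20} & $\cO(m\log^2 n)$ & weighted\\
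Mukhopadhyay and Nanongkai~\cite{mn} & $\cO(m\log^2 n/\log\log n+n\log^6 n)$ & weighted\\
Gawrychowski et al.~\cite{gmw21} & $\cO(m\log n+n^{1+\eps})$ & weighted\\
Ghaffari et al.~\cite{gnt} & $\cO(m\log n)$ and $\cO(m+n\log^3 n)$ & simple\\
\midrule
\textbf{Deterministic} & \textbf{Time} & \textbf{Graphs}\\
\midrule
Nagamochi and Ibaraki~\cite{ni} & $\cO(mn+n^2\log n)$ & weighted\\
Kawarabayashi and Thorup~\cite{kt} & $\cO(m\log^{12}n)$ & simple\\
Henzinger, Rao and Wang~\cite{hrw} & $\cO(m\log^2 n(\log\log n)^2)$ & simple\\
Li~\cite{li} & $m^{1+o(1)}$ & weighted\\
Henzinger, Li, Rao and Wang~\cite{hlrw} & $m\log^{\cO(1)}n$ & weighted\\
\bottomrule
\end{tabular}
\end{center}

The only bound in the table that is linear on non-sparse graphs requires both randomisation and a simple graph. The fast algorithms for weighted graphs follow Karger's scheme: they find a few spanning trees, one of which crosses a minimum cut at most twice, and search each tree separately. Gawrychowski et al.~\cite{gmw21} search one tree in $\cO(m+n^{1+\eps})$ time. However, one random tree is only guaranteed to be suitable with constant probability, and the remaining factor of $\log n$ in their bound is the number of trees.

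A deterministic algorithm has the further difficulty of finding the trees without sampling the edges. The constructions of~\cite{li,hlrw} take superlinear time. So does the recent deterministic sparsification algorithm of Li and Vaughn~\cite{lv}, which approximates all cuts to any constant accuracy in $m^{1+o(1)}+\tilde{\cO}(n^2)$ time.

\paragraph{Our results and techniques.}
Our main data structure resembles one in the linear-time algorithm of Bernardini, Bonizzoni and Gawrychowski~\cite{bbg} for incomplete directed perfect phylogeny. Adapting the sparsification technique of Eppstein et al.~\cite{egin}, they build a tree over just one side of a bipartite graph. Each node is in charge of its part of that side together with the whole other side, and it represents this subgraph by a small graph whose edges need not be edges of the input.

We use a similar tree for the bipartite graph formed by the rows and the columns of the adjacency matrix, with sums of weights in place of connected components. Our tree has constant depth, so the amortisation argument of~\cite{bbg} is not needed. The tree has two uses. First, because we may create edges that are not in the input, a greedy rule run on the tree rounds the graph to a sparse unweighted one. This replaces Karger's sampling. Second, the same tree returns the exact weight of any cut that consists of a few intervals of vertices, so it can be shared by all the spanning trees.

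Both uses require a numbering of the vertices in which every light cut consists of few intervals. We show how to find one in linear time, by running an almost-linear algorithm of van den Brand et al.~\cite{brand} only on small subgraphs. We also modify the search of a spanning tree so that it never needs the exact weight of a heavy cut. Together these steps give the following result.

\begin{restatable}{theorem}{linear}\label{thm:main}
For every fixed $\eps>0$, a minimum cut of a weighted undirected graph with $n$ vertices and $m$ edges can be found deterministically in $\cO(m+n^{1+\eps})$ time.
\end{restatable}

The coefficient of $m$ is $\cO(1/\eps)$. For non-sparse graphs the bound is optimal: in a $d$-regular $d$-edge-connected graph with all weights equal to $2$, lowering any one weight changes the minimum, so every weight has to be read. For sparse graphs we do not improve on the table, and the existence of a linear-time algorithm remains open.

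Several ingredients have earlier counterparts. As a structure for summing over rectangles, our tree is a range tree of large degree~\cite{bm}, which was used for minimum cuts in~\cite{gmw21}. Li~\cite{li} describes light cuts by a few sets of a hierarchy, and protects the remaining cuts by adding a light auxiliary graph; we keep this division. Our rounding rule is a hierarchical version of the greedy rules for chairman assignment~\cite{tijdeman}. Orders that cross every set of a family few times are a standard tool in range searching~\cite{cw}. Other borrowed ideas are credited where they are used.

\paragraph{Paper organization.}
Section~\ref{sec:prel} recalls Karger's scheme, introduces the decomposition tree, and reduces the problem to an ordered version, given a family of sets that we call a basis. Section~\ref{sec:basis} constructs a basis. Section~\ref{sec:skeleton} rounds an ordered instance to a sparse graph, and Section~\ref{sec:search} uses this graph to solve the instance exactly.

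\section{Preliminaries}\label{sec:prel}

\paragraph{Basic definitions.}
We work in the word RAM, and the weights are positive integers that fit in $\cO(1)$ words. The input graph $G=(V,E)$ is assumed to be connected, with $n\geq 2$. In a weighted graph we always discard loops and merge parallel edges, which takes linear time by radix sort. To \emph{contract} a set of vertices is to identify them; the set need not be connected.

For $S\subseteq V$, let $c(S)$ be the total weight of the edges with exactly one endpoint in $S$. We say that these edges \emph{cross} $S$. A \emph{cut} is a set $S$ other than $\emptyset$ and $V$, and $\lambda$ is the minimum of $c(S)$ over all cuts. An edge crossing the symmetric difference $X\sd Y$ crosses $X$ or $Y$, so in every graph
\begin{equation}\label{eq:sub}
c(X\sd Y)\leq c(X)+c(Y).
\end{equation}
When the vertices are numbered $1,\ldots,N$, an index $i<N$ is a \emph{breakpoint} of $S$ if exactly one of $i$ and $i+1$ belongs to $S$. The number of breakpoints is denoted by $b(S)$. It is the weight of $S$ in the unweighted path $\Gamma$ with edges $\{i,i+1\}$, so $b$ also satisfies~\eqref{eq:sub}.

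Throughout the paper $k$ is a fixed positive integer and $B=\lceil n^{1/k}\rceil$. The letters $n$ and $m$ always refer to the input graph. The notation $\hO(\cdot)$ hides factors of $n^{o(1)}$, which may depend on $k$. Our goal is a running time of $\cO(km)+\hO(nB^2)$.

\paragraph{Previous solutions.}
Algorithm~\ref{alg:karger} outlines the scheme of Karger~\cite{karger}. Its correctness does not depend on the skeleton or the trees being subgraphs of $G$.

\begin{algorithm}[ht]
Build a \emph{skeleton}: an unweighted multigraph $H$ on $V$ with small edge connectivity, in which the minimum cuts of $G$ are nearly minimum\;
Pack spanning trees into $H$\;
\For{\textnormal{each tree $T$ of the packing}}{
  Find the lightest cut of $G$ that is crossed by at most two edges of $T$\;
}
\Return the lightest cut found\;
\caption{An outline of Karger's algorithm.}\label{alg:karger}
\end{algorithm}

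For the packing we use the algorithm of Gabow, applied as in~\cite{karger} to the digraph that has two opposite arcs for each edge.

\begin{lemma}[Gabow~\cite{gabow}]\label{lem:gabow}
Let $H$ be a connected unweighted multigraph with at most $n$ vertices, $M=n^{\cO(1)}$ edges, and edge connectivity $\kappa$. In deterministic $\hO(\kappa M)$ time we can compute $\kappa$, together with $\kappa$ spanning trees of $H$ such that every edge belongs to at most two of them.
\end{lemma}

We also need tree cut sparsifiers. They were constructed deterministically in almost-linear time for unweighted graphs by Goranci et al.~\cite{grst}, and for polynomially bounded weights by van den Brand et al.

\begin{lemma}[van den Brand et al.~\cite{brand}]\label{lem:tcs}
There is an explicit integer $q=n^{o(1)}$ with the following property. Given a connected graph with at most $n$ vertices, $M$ edges and integer weights in $[1,n^6]$, we can compute in deterministic $\cO(q(M+n))$ time a weighted tree whose nodes include all the vertices. For every cut $S$ of the graph, the lightest cut of the tree that separates $S$ from the other vertices of the graph has weight between $c(S)$ and $q\cdot c(S)$.
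\end{lemma}

A graph with fewer than $n$ vertices is first padded with pendant vertices, so that its weights are polynomial in its size. We may assume that $q\geq k$.

\paragraph{Preliminary results.}
Consider a weighted graph $G$ on the vertices $1,\ldots,N$, where $N\leq n$, and let $A$ be its symmetric matrix of weights. We write $A[I,J]$ for the sum of the entries with row in $I$ and column in $J$, and call $I\times J$ a \emph{rectangle} if $I$ and $J$ are intervals. For a cut $S$ with complement $\bar S$ we have $c(S)=A[S,\bar S]$. Each of $S$ and $\bar S$ consists of at most $b(S)$ intervals, so $S\times\bar S$ is a disjoint union of at most $b(S)^2$ rectangles.

As in~\cite{bbg}, we decompose the columns and leave the rows undivided. For $d=0,\ldots,k$, cut the columns from left to right into intervals of length $B^{k-d}$, the last of which may be shorter. These intervals are the nodes at depth $d$ of the \emph{decomposition tree} $\DT(G)$, and the parent of a node is the interval at the previous depth that contains it. We denote by $C_v$ the columns of a node $v$. Every node has at most $B$ children, and the leaves are single columns. Any interval of columns is a disjoint union of at most $2kB$ sets $C_v$, and so is its complement.

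Node $v$ stores the nonzero entries in the columns $C_v$, sorted by row, together with their prefix sums. A binary search then gives the value
\[
F_v(y)=A[\{1,\ldots,y\},C_v]
\]
in $\cO(\log n)$ time.

\begin{lemma}\label{lem:dt}
If $G$ has $M$ edges, then $\DT(G)$ can be built in $\cO(k(M+N))$ time. Given the breakpoints of a cut $S$, we can then compute $c(S)$ in $\hO(b(S)^2B)$ time, and list the edges crossing $S$ in constant additional time per edge.
\end{lemma}

\begin{proof}
We bucket sort the nonzero entries by row. In this order, we append each entry to the lists of the $k+1$ nodes that contain its column. For a query, we split $S\times\bar S$ into rectangles, and the columns of each rectangle into at most $2kB$ nodes. The relevant entries of a node are consecutive in its list. Two binary searches locate them, and the prefix sums give their total.
\end{proof}

Lemma~\ref{lem:dt} is only useful for cuts with few breakpoints. This leads to the following ordered version of the problem, where $a$ is a positive integer.

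\begin{framed}
\noindent\textbf{Problem:} $a$-\OMC{} (Ordered Minimum Cut)

\noindent\textbf{Input:} a connected weighted graph $G$ on the vertices $1,\ldots,N$, with $2\leq N\leq n$ and at most $m$ edges, and an integer $\Lambda$.

\noindent\textbf{Promise:} (P1) $\lambda\leq\Lambda\leq a\lambda$; (P2) the total weight of the edges is at most $a\Lambda n$; (P3) every cut $S$ with $c(S)\leq2\lambda$ has $b(S)\leq a$.

\noindent\textbf{Output:} a minimum cut of $G$.
\end{framed}

We obtain the numbering from a \emph{laminar} family, that is, a family of distinct nonempty subsets of $V$ any two of which are nested or disjoint. Such a family has fewer than $2n$ members. We store it as its inclusion forest, with a pointer from each vertex to the smallest member containing it. A depth-first traversal numbers the vertices so that all members become intervals.

A laminar family $\cL$ with $V\in\cL$ is an \emph{$\alpha$-basis} of $G$ if every $S\subseteq V$ can be written as
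\[
S=X_1\sd\cdots\sd X_r,\qquad\text{where } X_i\in\cL \text{ and } \sum_{i=1}^r c(X_i)\leq\alpha\cdot c(S).
\]
We call this a \emph{representation} of $S$.

\begin{lemma}\label{lem:red}
Given an $\alpha$-basis of $G$ for an integer $\alpha$, finding a minimum cut of $G$ reduces in $\cO(km)+\hO(nB)$ time to one instance of $4\alpha$-\OMC{}.
\end{lemma}

\begin{proof}
We number the vertices so that the members of the basis are intervals, and compute $c(X)$ for every member $X$ by Lemma~\ref{lem:dt}. Let $\Lambda$ be the smallest of these values over $X\neq V$. Clearly $\Lambda\geq\lambda$. A representation of a minimum cut uses some member other than $V$, so $\Lambda\leq\alpha\lambda$.

Call a member $X$ \emph{light} if $c(X)\leq2\alpha\Lambda$. We contract every class of vertices that belong to the same light members, and renumber the resulting vertices so that the light members are intervals. Every remaining edge crosses a light member. The total weight is therefore at most $2n\cdot2\alpha\Lambda$, which is (P2).

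Let $S$ be a cut of $G$ with $c(S)\leq2\lambda$. The members in its representation have total weight at most $2\alpha\lambda$. Hence all of them are light, and at most $2\alpha$ of them differ from $V$. The first fact shows that $S$ is a union of classes. In particular the contraction preserves the minimum cuts, and (P1) holds. The second fact gives $b(S)\leq4\alpha$ by~\eqref{eq:sub}, because an interval has at most two breakpoints and $V$ has none. This is (P3).
\end{proof}

\section{An $n^{o(1)}$-Basis in $\cO(km)+\hO(nB)$ Time}\label{sec:basis}

We first observe that a tree cut sparsifier gives a basis.

\begin{lemma}\label{lem:slow}
For a graph as in Lemma~\ref{lem:tcs}, a $q$-basis can be computed in $\cO(q(M+n))$ time.
\end{lemma}

\begin{proof}
Root the tree of Lemma~\ref{lem:tcs}. For each of its edges $g$, let $X_g$ be the set of vertices of the graph that lie below $g$. These sets and $V$, with empty sets and repetitions removed, form a laminar family. As $g$ separates $X_g$ from the other vertices, $c(X_g)$ is at most the weight of $g$.

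Given a cut $S$, take the lightest cut of the tree that separates $S$ from $V\setminus S$, and let $D$ be the set of tree edges crossing it. A vertex is on the side opposite to the root exactly when it lies below an odd number of edges of $D$. So the symmetric difference of the sets $X_g$ with $g\in D$ is $S$ or $V\setminus S$, and in the latter case we add $V$ at no cost. The total weight of these sets is at most the weight of $D$, hence at most $q\cdot c(S)$.
\end{proof}

Applied to the whole graph, Lemma~\ref{lem:slow} is too slow by a factor of $q$. We will apply it to a subgraph with about $m/q$ edges that approximates the cuts with a small side. We then keep the small sets of the resulting basis, contract the graph, and repeat. As in the minimum spanning tree algorithm of Fredman and Tarjan~\cite{ft}, each pass over the edges reduces the number of vertices by a large factor.

In the next two lemmas $G=(V,E)$ is a connected graph with $N\leq n$ vertices, at most $m$ edges, and integer weights in $[1,n^6]$. Let $K=4B$. A set of vertices is \emph{small} if it has at most $K$ elements, and \emph{big} otherwise. We write $c_R$ for the weight of cuts in a subgraph $R$.

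\begin{lemma}\label{lem:heavy}
In $\cO(m)$ time we can find a connected spanning subgraph $R$ of $G$ with $\cO(m/q+NK)$ edges such that $c(X)\leq(q+1)c_R(X)$ for every small set $X$.
\end{lemma}

\begin{proof}
A vertex $u$ with $d_u$ incident edges selects the $K+\lceil d_u/q\rceil$ heaviest of them, or all of them if it has fewer. This takes $\cO(d_u)$ time~\cite{select}. The subgraph $R$ consists of the selected edges and an arbitrary spanning tree of $G$.

Let $X$ be small, and suppose that $u\in X$ did not select all its edges. There are no parallel edges, so fewer than $K$ edges join $u$ to $X$. Thus at least $d_u/q$ of the edges selected by $u$ cross $X$. Each of them is at least as heavy as each of the at most $d_u$ edges that $u$ did not select. So among the edges at $u$ that cross $X$, those not selected by $u$ weigh at most $q$ times as much as those selected by $u$. This is also true if $u$ selected all its edges, and summing over $u\in X$ proves the lemma.
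\end{proof}

A basis of $R$ may have many big members, arranged in long chains. We keep only the cheapest member from each stretch of a chain. The same device appears in Madry's construction of $j$-trees~\cite{madry}.

\begin{lemma}\label{lem:phase}
Let $\gamma=2q(q+1)$. In $\cO(m)+\hO(nB)$ time we can compute a partition of $V$ into at most $\max\{1,N/B\}$ parts, and a laminar family $\cS$ with each member contained in one part, such that every $S\subseteq V$ can be written as
\[
S=S'\sd Y_1\sd\cdots\sd Y_r,
\]
where $S'$ is a union of parts, $Y_i\in\cS$, and $\sum_i c(Y_i)\leq\gamma\cdot c(S)$.
\end{lemma}

\begin{proof}
We compute the subgraph $R$ of Lemma~\ref{lem:heavy}, a $q$-basis $\cL$ of $R$ by Lemma~\ref{lem:slow}, and the values $c_R(X)$ for $X\in\cL$ by Lemma~\ref{lem:dt}. Since $k\leq q$, this fits in the claimed time. If $N\leq K$ then all sets are small, and by Lemma~\ref{lem:heavy} we can return $\cS=\cL$ with a single part. Assume from now on that $N>K$.

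The \emph{layer} of a big member $X$ is the set of vertices for which $X$ is the smallest big member containing them. The layers are disjoint and cover $V$. A big member that meets a small member contains it, so every small member lies in one layer.

The big members form a rooted tree with fewer than $N/K$ leaves. We divide this tree into chains. A chain starts at a member with either no big children or at least two, and continues upwards through members with exactly one big child. There are fewer than $2N/K$ chains. We further divide each chain, from the bottom, into maximal \emph{segments} $X_1\subset\cdots\subset X_s$ with $|X_s\setminus X_1|\leq K$. If such a segment is followed in its chain by $X_{s+1}$, then the layers of $X_2,\ldots,X_{s+1}$ contain more than $K$ vertices. No layer is counted for two segments, so there are at most $3N/K$ segments in total.

In each segment we \emph{mark} one member with the smallest value of $c_R$. For a big member $X$, let $X^*$ be the marked member of its segment. The parts are the classes of vertices that belong to the same marked members. As the marked members form a laminar family, there are at most $3N/K+1\leq N/B$ parts. The family $\cS$ consists of the small members of $\cL$ and the nonempty sets $X\sd X^*$. These are $\cO(N)$ small sets, so they can be listed explicitly, and arranged in a forest, in $\hO(NK)$ time.

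We check that $\cS$ is laminar. Suppose that $X_t$ is the marked member of the segment $X_1\subset\cdots\subset X_s$. The set $X_j\sd X_t$ is the union of the layers of $X_{t+1},\ldots,X_j$ if $j>t$, and of $X_{j+1},\ldots,X_t$ if $j<t$. These sets form two nested sequences, disjoint from each other and from the sets of the other segments. A small member of $\cL$ lies in one layer, so it is contained in or disjoint from each of them.

Next, no marked member splits a set of $\cS$. This is clear for the small members of $\cL$. The set $X_j\sd X_t$ is not split by $X_t$. Any big member outside the segment contains $X_s$, is disjoint from $X_s$, or is contained in $X_1$, so it does not split $X_j\sd X_t$ either. Hence every set of $\cS$ lies in one part.

Finally, take a representation of $S$ in the basis $\cL$ of $R$. The values $c_R(X)$ of its members sum to at most $q\cdot c_R(S)\leq q\cdot c(S)$. For a small member $X$ of the representation put $Y=X$. For a big one put $Y=X\sd X^*$, so that $X=X^*\sd Y$. In both cases $Y$ is small, and $c_R(Y)\leq2c_R(X)$ by~\eqref{eq:sub} and the choice of $X^*$. Lemma~\ref{lem:heavy} gives $c(Y)\leq2(q+1)c_R(X)$. The nonempty sets $Y$ therefore have total weight at most $\gamma\cdot c(S)$. We take $S'$ to be the symmetric difference of the sets $X^*$, which is a union of parts.
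\end{proof}

It remains to iterate Lemma~\ref{lem:phase}, and to remove the bound on the weights.

\begin{lemma}\label{lem:basis}
In $\cO(km)+\hO(nB)$ time we can lower some weights of the input graph without changing its minimum cuts, and compute an $\alpha$-basis of the result for $\alpha=2(1+\gamma)^k=n^{o(1)}$.
\end{lemma}

\begin{proof}
Suppose first that the weights are at most $n^4$, so that they stay below $n^6$ under contractions. We apply Lemma~\ref{lem:phase}, contract the parts, and recursively compute an $\alpha'$-basis $\cL'$ of the contracted graph. We view the members of $\cL'$ as unions of parts. Then $\cS\cup\cL'$ is laminar, and its forest is obtained by attaching the forest of $\cS$ below that of $\cL'$ and merging equal sets.

Write a set $S$ as in Lemma~\ref{lem:phase}. By~\eqref{eq:sub} we have $c(S')\leq(1+\gamma)c(S)$, so representing $S'$ in $\cL'$ gives a representation of $S$ of total weight at most
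\[
\bigl(\gamma+\alpha'(1+\gamma)\bigr)c(S)=\bigl((1+\gamma)(1+\alpha')-1\bigr)c(S).
\]
After at most $k$ contractions a single vertex remains, and that graph has a $0$-basis. We thus obtain a $(1+\gamma)^k$-basis in $\cO(km)+\hO(nB)$ time.

For general weights, we compute a maximum spanning tree in $\cO(m+n\log n)$ time~\cite{ft}, and let $\beta$ be the weight of its lightest edge. Every cut is crossed by the tree, and the cut obtained by removing that edge from the tree is crossed only by edges of weight at most $\beta$. So $\beta\leq\lambda<n^2\beta$, and lowering all larger weights to $n^2\beta$ does not change the minimum cuts. Now form an auxiliary graph by replacing each weight $w$ with $\lceil n^2w/\beta\rceil\leq n^4$. As $c(S)\geq\beta$ and there are fewer than $n^2$ edges, the auxiliary weight of every cut $S$ is between $(n^2/\beta)c(S)$ and $2(n^2/\beta)c(S)$. A $(1+\gamma)^k$-basis of the auxiliary graph is therefore the required basis.
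\end{proof}

\section{A Skeleton in $\cO(km)+\hO(nB^2)$ Time}\label{sec:skeleton}

From now on $(G,\Lambda)$ is an instance of $a$-\OMC{} with $a=n^{o(1)}$, and $A$ is the matrix of $G$. We build $\DT(G)$ in $\cO(km)$ time. This is our last pass over the edges: every later access to $G$ is a query to this tree.

To construct the skeleton, we approximate $A$ by tokens of a fixed weight. Each node of $\DT(G)$ represents its columns by a sequence of tokens, and divides these tokens among its children. A token may end at an entry where $A$ is zero.

\begin{lemma}\label{lem:round}
Let $\rho>0$, and let $t$ be the sum of the entries of $A$ divided by $\rho$ and rounded up. In $\hO(N+tB)$ time we can compute the nonzero entries of a nonnegative integer matrix $Z$, with entries summing to $t$, such that every rectangle $I\times J$ satisfies
\[
\bigl|\rho Z[I,J]-A[I,J]\bigr|\leq4kB\rho.
\]
\end{lemma}

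\begin{proof}
Initially $Z=0$. Each node $v$ of $\DT(G)$ keeps a counter $z_v$, equal to the sum of the entries of $Z$ in the columns $C_v$. We process the rows $y=1,\ldots,N$ in order, and call $v$ \emph{hungry} if $\rho z_v<F_v(y)$. For an inner node, both $z_v$ and $F_v(y)$ are sums over the children, so a hungry inner node has a hungry child. As long as the root is hungry, we walk down through hungry nodes to a leaf $x$, increase the entry of $Z$ in row $y$ and column $x$ by one, and update the counters on the path. There are exactly $t$ walks, each taking $\cO(kB\log n)$ time.

A counter grows only when its node is hungry, and $F_v(y)$ is nondecreasing in $y$. Hence $\rho z_v<F_v(y)+\rho$ at all times. For a set $J$ of columns let
\[
\Delta_y(J)=\rho Z[\{1,\ldots,y\},J]-A[\{1,\ldots,y\},J].
\]
At the moment when row $y$ is finished we have $\Delta_y(C_v)=\rho z_v-F_v(y)<\rho$ for every node $v$. Also $\Delta_y(\{1,\ldots,N\})\geq0$, because the root is no longer hungry.

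Let $J$ be an interval with complement $\bar J$. Each of them is a disjoint union of at most $2kB$ sets $C_v$, so $\Delta_y(J)$ and $\Delta_y(\bar J)$ are both at most $2kB\rho$. Their sum is nonnegative, which gives $|\Delta_y(J)|\leq2kB\rho$. The error on a rectangle is the difference of two such values, with $\Delta_0(J)=0$.
\end{proof}

The matrix $Z$ approximates the cuts with few breakpoints. To ensure that no other cut becomes light, we add copies of the path $\Gamma$.

\begin{lemma}\label{lem:skeleton}
In $\hO(nB^2)$ time we can compute an unweighted multigraph $H$ on the vertices of $G$ with $\hO(nB)$ edges, and a number $\rho$ with $\Lambda/\rho=\hO(B)$, such that the following holds. If $h(S)$ denotes $\rho/2$ times the number of edges of $H$ crossing $S$, then
\begin{enumerate}
\item[(a)] $h(S)\geq\min\{c(S),2\lambda\}$ for every cut $S$;
\item[(b)] $h(S)\leq\frac54\lambda$ for every minimum cut $S$ of $G$.
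\end{enumerate}
\end{lemma}

\begin{proof}
We set
\[
b_0=16a^2,\qquad p=8kBb_0^2,\qquad \tau=\frac{\Lambda}{8a^2},\qquad \rho=\frac{2\tau}{p}.
\]
Thus $\Lambda/\rho=4a^2p=\hO(B)$ is an integer, and all comparisons in Lemma~\ref{lem:round} can be made in integer arithmetic. By (P2) the entries of $A$ sum to at most $2a\Lambda n$, so $t=\hO(nB)$ and $Z$ is computed in $\hO(nB^2)$ time. For each ordered pair $x\neq y$ we put $Z_{xy}$ edges $\{x,y\}$ in $H$. We then add $p$ copies of $\Gamma$. For every cut $S$,
\[
h(S)=\frac{\rho}{2}\bigl(Z[S,\bar S]+Z[\bar S,S]\bigr)+\tau\, b(S).
\]

If $b(S)>b_0$, then $h(S)\geq\tau b_0=2\Lambda\geq2\lambda$. Otherwise each of $S\times\bar S$ and $\bar S\times S$ consists of at most $b_0^2$ rectangles. By Lemma~\ref{lem:round}, the first term then differs from $c(S)$ by at most $4kB\rho b_0^2=\tau$. Since $b(S)\geq1$, we obtain
\[
c(S)\leq h(S)\leq c(S)+2\tau\, b(S).
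\]
This proves (a). For a minimum cut, (P3) gives $b(S)\leq a\leq b_0$, and (P1) gives $2\tau a=\Lambda/(4a)\leq\lambda/4$. This proves (b).
\end{proof}

\section{\OMC{} in $\cO(km)+\hO(nB^2)$ Time}\label{sec:search}

Fix a minimum cut $S^*$ of $G$. By Lemma~\ref{lem:skeleton} the skeleton $H$ is connected. Let $\kappa$ be its edge connectivity, and let $\mu=\kappa\rho/2$ be the minimum of $h$ over all cuts. The same lemma gives
\begin{equation}\label{eq:mu}
\lambda\leq\mu\leq h(S^*)\leq\tfrac54\lambda.
\end{equation}
Consequently $\kappa=\hO(B)$, and $S^*$ is crossed by at most $\frac54\kappa$ edges of $H$. We apply Lemma~\ref{lem:gabow} to $H$, and obtain $\kappa$, $\mu$ and $\kappa$ spanning trees in $\hO(nB^2)$ time. Together the trees cross $S^*$ at most $\frac52\kappa$ times, so one of them crosses it at most twice. It remains to search each tree in $\hO(nB)$ time, which may be much less than the size of $G$.

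Consider one tree $T$ and root it. For an edge $e$ of $T$, let $S_e$ be the set of vertices below $e$. Up to complement, the cuts crossed by one edge of $T$ are the sets $S_e$, and those crossed by two edges are the sets $S_e\sd S_f$ with $e\neq f$. We call all these cuts \emph{candidates}. To \emph{probe} a candidate $S$ is to return $c(S)$ if $b(S)\leq a$, and $\infty$ otherwise. Here $b(S)$ always refers to the numbering of the \OMC{} instance. By (P3), a probe returns the true weight whenever that weight is at most $2\lambda$.

\begin{lemma}\label{lem:probe}
After preprocessing $T$ in $\hO(nB)$ time, we can compute $h(S)$ and probe $S$ in $\hO(B)$ time for any candidate $S$, specified by its one or two tree edges.
\end{lemma}

\begin{proof}
We build the decomposition trees of $H$ and of $\Gamma$, with the vertices numbered in the preorder of $T$. In this second numbering every $S_e$ is an interval, so a candidate has at most four breakpoints. By Lemma~\ref{lem:dt}, the first tree gives $h(S)$ and the second gives $b(S)$, both in $\hO(B)$ time. If $b(S)\leq a$, we list the edges of $\Gamma$ crossing $S$. They are the breakpoints of $S$ in the original numbering, so $\DT(G)$ gives $c(S)$ in $\hO(a^2B)=\hO(B)$ time.
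\end{proof}

There are quadratically many candidates. Following~\cite{mn,gmw21}, we arrange the relevant ones in matrices with monotone row minima. A \emph{block} consists of two sequences $e_1,\ldots,e_r$ and $f_1,\ldots,f_s$ of distinct edges that appear along a simple path of $T$ in the order
\[
e_r,\ldots,e_1,f_1,\ldots,f_s,
\]
not necessarily consecutively. Its \emph{size} is $r+s$. Its entry in row $i$ and column $j$ is the candidate defined by $e_i$ and $f_j$.

The next lemma uses the notion of interest from~\cite{mn}, with a lower threshold so that it covers nearly minimum cuts, as in~\cite{agl}. Its proof refers only to $H$.

\begin{lemma}\label{lem:blocks}
In $\hO(nB)$ time we can find blocks of total size $\cO(n\log n)$ such that every candidate $S_e\sd S_f$ crossed by at most $\frac54\kappa$ edges of $H$ is an entry of some block.
\end{lemma}

\begin{proof}
Using the heavy path decomposition~\cite{st}, we partition the edges of $T$ into paths, called heavy paths, so that any path of $T$ shares edges with $\cO(\log n)$ of them. For each heavy path we make a block from its two halves and recurse on both. These blocks have total size $\cO(n\log n)$, and they cover all pairs of edges on a common heavy path.

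The \emph{route} of an edge of $H$ is the path of $T$ between its endpoints. Let $H_e$ be the set of edges of $H$ whose routes contain $e$; these are the edges crossing $S_e$. We say that $e$ is \emph{interested} in a heavy path $Q$ if more than a third of the edges in $H_e$ have routes sharing an edge with $Q$. Each route meets $\cO(\log n)$ heavy paths in this way, so $e$ is interested in $\cO(\log n)$ of them.

To find them, we sweep along each heavy path $P$ and maintain $H_e$ for the current edge $e$. For each $Q$ we maintain the number of routes in $H_e$ that share an edge with $Q$, and keep these counts in a balanced search tree ordered by value. A route intersects $P$ in a subpath, so it enters and leaves once during the sweep. It takes part in $\cO(\log n)$ sweeps, and changes $\cO(\log n)$ counts in each. The total time is $\cO(\log^3n)$ per edge of $H$.

For each pair of distinct heavy paths $P$ and $Q$, consider the edges of $P$ interested in $Q$ and the edges of $Q$ interested in $P$. We obtain all the nonempty lists by sorting, and their total length is $\cO(n\log n)$. When both lists of a pair are nonempty, we split $P$ at its vertex nearest to $Q$, and $Q$ at its vertex nearest to $P$. Each piece of $P$ lies on a common simple path with each piece of $Q$, so the two lists give at most four blocks.

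Now let $e\in P$ and $f\in Q$ define a candidate as in the statement. The edges of $H$ crossing it form the set $H_e\sd H_f$. Since $|H_e|\geq\kappa$ and $|H_f|\geq\kappa$,
\[
2|H_e\cap H_f|=|H_e|+|H_f|-|H_e\sd H_f|\geq|H_e|-\tfrac14\kappa\geq\tfrac34|H_e|.
\]
So $e$ is interested in $Q$, and by symmetry $f$ is interested in $P$. The pair therefore appears in one of the blocks.
\end{proof}

The usual search of a block finds the minimum of one row and uses its position to restrict the others. If all the cuts in that row are heavy, then our probes may fail to locate the minimum. We use the skeleton to remove such rows beforehand.

\begin{lemma}\label{lem:search}
A block of size $\ell$ can be searched in $\hO(\ell B)$ time so that, if one of its entries is a minimum cut of $G$, then some probe returns $\lambda$.
\end{lemma}

\begin{proof}
Let $U_i$ be the vertex set of the component of $T-e_i$ that does not contain $f_1$, and let $W_j$ be that of the component of $T-f_j$ that does not contain $e_1$. Then $U_1\supset U_2\supset\cdots$ and $W_1\supset W_2\supset\cdots$, and $U_1\cap W_1=\emptyset$. The entry in row $i$ and column $j$ is $U_i\cup W_j$ up to complement, and its weight is
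\[
c_{ij}=c(U_i)+c(W_j)-2A[U_i,W_j].
\]
For $i<i'$ and $j<j'$ this gives the Monge inequality
\[
c_{ij}+c_{i'j'}-c_{ij'}-c_{i'j}=-2A[U_i\setminus U_{i'},W_j\setminus W_{j'}]\leq0.
\]
It follows that the leftmost minimum of row $i'$ is not to the left of the leftmost minimum of row $i$. Indeed, if they were in columns $j$ and $j'$ respectively, with $j<j'$, then $c_{ij}>c_{ij'}$ and $c_{i'j'}\geq c_{i'j}$ would contradict the inequality. The argument applies to any graph with nonnegative weights, and so to $h$ as well.

Therefore the leftmost minima of any set of rows can be found with $\cO(\ell\log n)$ evaluations. We scan the middle row within the current range of columns, find the column $j$ of its leftmost minimum, and recurse on the earlier rows with the columns up to $j$ and on the later rows with the columns from $j$ on.

We run this procedure twice. The first run uses $h$, and we keep only the rows whose minimum is at most $\frac54\mu$. By Lemma~\ref{lem:skeleton}(b) and~\eqref{eq:mu}, a row containing a minimum cut of $G$ is kept. Conversely, every kept row has an entry $S$ with $h(S)\leq\frac{25}{16}\lambda<2\lambda$, and then $c(S)<2\lambda$ by Lemma~\ref{lem:skeleton}(a).

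The second run is on the kept rows, and evaluates entries by probes. In a kept row, the entries minimising $c$ have weight below $2\lambda$, so their probes are exact. The probe of any other entry returns a strictly larger value, possibly $\infty$. By induction on the recursion, each scanned range contains the leftmost minimum of $c$ in its row, and the scan finds it. So we obtain the true minimum of every kept row. The time bound follows from Lemma~\ref{lem:probe}.
\end{proof}

For each of the $\kappa$ trees, we probe all the sets $S_e$, construct the blocks of Lemma~\ref{lem:blocks}, and search them by Lemma~\ref{lem:search}. We return the candidate whose probe gave the smallest value. Every finite value returned by a probe is the true weight of a cut. In a tree that crosses $S^*$ at most twice, $S^*$ or its complement is either a set $S_e$ or an entry of a block, so some probe returns $\lambda$. The answer is thus a minimum cut.

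Each tree takes $\hO(nB)$ time, and there are $\hO(B)$ trees. Including the construction of $\DT(G)$ and $H$, we solve $a$-\OMC{} in $\cO(km)+\hO(nB^2)$ time. By Lemmas~\ref{lem:red} and~\ref{lem:basis}, a minimum cut of the input graph is found in $\cO(km)+n^{1+2/k+o(1)}$ time. Choosing $k=\lceil3/\eps\rceil$ completes the proof of our main result.

\linear*

\end{document}
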